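\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}\newtheorem{defn}{Definition}
\theoremstyle{remark}\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Lifetime and Destruction of Transport Barriers\\ in Chaotically Forced Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long the KAM-type transport barriers of an incompressible flow survive deterministic chaotic forcing. The velocity field is $u_0(x)+\eps f(t/\delta)u_1(x)$, where the signal $f$ is generated by a hyperbolic system. For an open and dense set of pairs $(u_0,u_1)$ and all small $\delta$, we prove exponential mixing at a rate of at least $c\,\eps^2\delta$, however small the amplitude $\eps$ is. The boundary of every material region then stretches exponentially, so no generalized KAM torus persists. The rate is sharp: Diophantine tori of $u_0$ confine fluid up to times $(\eps^2\delta)^{-1+o(1)}$. We also obtain a non-perturbative mixing criterion of Furstenberg type. We verify our hypotheses for all amplitude-modulated ABC flows with $BC\neq0$.
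\end{abstract}
\maketitle

\section{Introduction}

Coherent vortices carry heat, salt and pollutants over long distances because their boundaries resist mixing. In steady, periodic and quasiperiodic models, such boundaries are the invariant tori of KAM theory \cite{CS,JS}. Real flows have none of these recurrences. Blazevski and Haller \cite{BH} therefore defined elliptic transport barriers in three dimensions through finite-time deformation. In a chaotically forced ABC flow, they computed tori that stayed coherent beyond the time interval used to construct them. Similar generalized KAM curves and jet cores have been computed in two dimensions \cite{HFH,FBH}.

These computations raise a basic question. Are such barriers true counterparts of KAM tori, or are they transient? If they are transient, what sets their lifetime, and what follows their breakdown?

Existing results do not settle this. KAM theory extends to perturbations whose aperiodic part decays in time \cite{MW}, while Nekhoroshev estimates give confinement over finite times \cite{WM}. Averaging theory \cite{Kh} describes a slow diffusion of particles under weak random forcing, but it does not control the advected pattern on all scales and for all times.

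Exponential mixing is known for many flows driven by independent or Markovian noise \cite{DKK,BBPS,BCZG,BFPS}, including ABC shears with random phases and amplitudes \cite{CZNF}. The closest results to ours are those of DeWitt and Dolgopyat \cite{DD} and of DeWitt, Dolgopyat and Zhang \cite{DDZ}, who obtain spectral gaps for independent compositions of maps that expand covectors on average. Mixing of this kind is stable under small changes of the noise \cite{ACF}, and explicit rates are available in special randomized models \cite{LS}. For deterministic hyperbolic driving, rates are known for compact group extensions \cite{Do} and for certain systems with one center direction \cite{CF}. Exponentially mixing steady flows can also be specially constructed \cite{JZ}. We know of no earlier result giving the mixing rate of a general steady flow under weak forcing, whether chaotic or random.

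We consider forcing of amplitude $\eps$ and time scale $\delta$, produced by a hyperbolic system. For small $\delta$, and under an explicit and generic condition on the spatial structure of the flow, we prove the following.
\begin{description}
\item[B1] KAM barriers of the unforced flow \emph{confine fluid} up to times $(\eps^2\delta)^{-1+o(1)}$.
\item[B2] On the time scale $(\eps^2\delta)^{-1}$, \emph{all barriers are lost}. The whole domain mixes exponentially, with constants independent of $\eps$ and $\delta$.
\end{description}

The main result is B2. Its proof uses no Lyapunov exponents and no smoothing by noise. We construct an observable whose mean drift computed forward in time differs from its mean drift computed backward in time. A subharmonicity argument converts this mismatch into exponential decay of correlations.

Several ingredients have known ancestors. Our hypothesis is modeled on Furstenberg's criterion \cite{Fu} and its holonomy version \cite{BGV}. Invariant states as obstructions to decay appear in the theory of amenable representations \cite{Be}; see \cite{St} for group extensions of Gibbs systems. The comparison of forward and backward martingales comes from \cite{LZ,Pe}. Pseudodifferential operators were applied to random mixing in \cite{BFPS,DD}.

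We first state the general results and give a test for their hypothesis. We then apply the test to the forced ABC flow. Proofs of the general results are in the appendices.

\section{Set-up and notation}

Let $M$ be a closed, connected Riemannian manifold of dimension $d\ge2$ with $\vol M=1$. The main example is the three-torus. Consider
\begin{equation}\label{eq:gen}
\dot x=v_\omega(x,t),\qquad x\in M,
\end{equation}
with flow map $F_{t_0}^t=F_{t_0}^t(\omega)$. The velocity is divergence-free and piecewise continuous in $t$. Each of its spatial derivatives is bounded uniformly in $(\omega,t)$.

The label $\omega=(\omega_i)_{i\in\mathbb Z}$ is an orbit of the driving system. It ranges over a mixing subshift of finite type $(\Sigma,\sigma)$, equipped with the Gibbs measure $\mu$ of a H\"older potential. We write $\E$ for the average over $\mu$. Let $n(t;\omega,\omega')$ be the distance from $t$ to the set $\{i:\omega_i\ne\omega_i'\}$. We call \eqref{eq:gen} \emph{chaotically driven} if, for some $K,\lambda>0$,
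\begin{equation}\label{eq:holder}
v_{\sigma\omega}(\cdot,t)=v_\omega(\cdot,t+1),\qquad
\|v_\omega(\cdot,t)-v_{\omega'}(\cdot,t)\|_{C^1}\le Ke^{-\lambda n(t;\omega,\omega')}.
\end{equation}
A \emph{chaotic signal} is a piecewise continuous scalar function $f_\omega(t)$, with $|f|\le1$, that has the two properties \eqref{eq:holder} and satisfies
\begin{equation}\label{eq:var}
\sup_{n}\operatorname{Var}\int_0^nf_\omega(t)\,dt=\infty .
\end{equation}
Condition \eqref{eq:var} holds when the power spectrum of $f$ is positive at zero frequency.

Suppose that the period map of a periodically forced oscillator has a mixing hyperbolic basic set. A Markov partition then shows that smooth observables along its orbits satisfy \eqref{eq:holder} \cite{Bo}. Examples are hyperbolic attractors with their physical measures, and the horseshoes of the forced Duffing oscillator \cite{GH}. The only random quantity is the initial condition of the oscillator.

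Given smooth divergence-free fields $u_0,u_1$ and a chaotic signal $f$, our main object is
\begin{equation}\label{eq:forced}
\dot x=u_0(x)+\eps f_\omega(t/\delta)\,u_1(x),\qquad\quad \gamma:=\eps^2\delta .
\end{equation}
We write $H$ for the space of complex $L^2$ functions on $M$ with zero mean, and $\|\cdot\|$ for its norm and for the operator norm. The unit cotangent bundle $S^*M$ is the space of co-oriented tangent hyperplanes, so every $C^1$ diffeomorphism acts on it. The constants $c,K>0$ may change from line to line. They never depend on $\eps$, $\delta$, $\omega$ or time.

\section{Transport barriers under chaotic forcing}

We first exclude structures that no choice of forcing could break.

\begin{defn}
A group of volume-preserving $C^1$ diffeomorphisms of $M$ is \emph{nondegenerate} if it leaves invariant
\begin{description}
\item[(i)] no probability measure on $S^*M$, and
\item[(ii)] no nonzero finite-dimensional subspace of $H$.
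\end{description}
A pair $(u_0,u_1)$ is nondegenerate if the group generated by the two flows is.
\end{defn}

Condition (i) rules out, for instance, a plane field preserved by both flows. Condition (ii) rules out a common first integral. Neither condition restricts $u_0$ alone, which may be integrable or may have vortices inside a chaotic sea.

\begin{thm}[Destruction of transport barriers]\label{thm:mix}
Let $(u_0,u_1)$ be nondegenerate and let $f$ be a chaotic signal. There are $\delta_0,c,K>0$ such that the following holds for \eqref{eq:forced} whenever $0<\eps\le1$ and $0<\delta\le\delta_0$.
\begin{description}
\item[(i)] For all $\phi,\psi\in H$ and $t\ge0$,
\[
\E\,\Big|\int_M\phi(x)\,\psi(F_0^t(x))\,dx\Big|^2\le Ke^{-c\gamma t}\|\phi\|^2\|\psi\|^2 .
\]
\item[(ii)] For almost every $\omega$ there is $D<\infty$ such that, for all mean-zero $\phi\in H^1$ and all $t\ge0$,
\[
\|\phi\circ(F_0^t)^{-1}\|_{H^{-1}}\le De^{-c\gamma t}\|\phi\|_{H^1}.
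\]
\item[(iii)] For almost every $\omega$, every region $V$ with Lipschitz boundary and $0<\vol V<1$ satisfies
\[
\liminf_{t\to\infty}\frac1t\log\area\big(F_0^t(\partial V)\big)\ge c\gamma .
\]
\end{description}
\end{thm}
\begin{proof}See \ref{app:mix}.\end{proof}

\begin{rem}
The region in (iii) may be chosen with full knowledge of the signal, including its future. Hence no material vortex boundary remains free of filamentation, whichever method is used to select it.
\end{rem}

The next theorem shows that $1/\gamma$ is the correct time scale. By a \emph{Diophantine barrier} we mean a smooth $u_0$-invariant torus of codimension one, on which the flow is smoothly conjugate to a linear flow with Diophantine frequency vector.

\begin{thm}[Lifetime of elliptic barriers]\label{thm:life}
Suppose that $\E f_\omega(t)=0$ for all $t$. There is $\delta_0>0$ such that the following holds for \eqref{eq:forced} whenever $0<\eps\le1$ and $0<\delta\le\delta_0$.
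\begin{description}
\item[(i)] If $V$ is bounded by a Diophantine barrier, then for every $\kappa\in(0,1)$,
\[
\E\vol\big(F_0^t(V)\setminus V\big)\le K_\kappa\gamma^{\kappa/3}\qquad\text{for }0\le t\le\gamma^{-1+\kappa}.
\]
\item[(ii)] If $\phi\in H$ is a smooth real first integral of $u_0$, then
\[
\E\int_M\phi(x)\,\phi(F_0^t(x))\,dx\ge\|\phi\|^2-K_\phi\,\gamma t .
\]
\end{description}
\end{thm}
\begin{proof}See \ref{app:life}.\end{proof}

\begin{rem}
For a nondegenerate pair, Theorem \ref{thm:mix}(i) gives
\[
\E\,\big|\vol(F_0^t(V)\cap V)-(\vol V)^2\big|^2\le Ke^{-c\gamma t}.
\]
A vortex thus retains almost all its fluid at time $\gamma^{-1+\kappa}$, and is fully mixed with its surroundings once $t\gg\gamma^{-1}$. When $u_0$ has a nonconstant smooth first integral, the rate in Theorem \ref{thm:mix}(i) is optimal up to the constant $c$.
\end{rem}

The same mechanism works for general chaotically driven flows. Let $L$ bound the norm of the rate-of-strain tensor $\frac12(\nabla v_\omega+\nabla v_\omega^*)$, and assume $\lambda>2L$. If $p,q\in\Sigma$ differ in finitely many symbols, then the limits
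\[
h^\pm_{p,q}=\lim_{a\to\pm\infty}F_a^0(q)\circ F_0^a(p)
\]
exist in $C^1$ (\ref{app:gen}). The \emph{scattering map} $S_{p,q}=(h^+_{p,q})^{-1}\circ h^-_{p,q}$ records the net effect on the fluid of replacing the history $p$ by $q$.

\begin{thm}[General criterion for the absence of barriers]\label{thm:gen}
Let \eqref{eq:gen} be chaotically driven with $\lambda>2L$. Suppose that, for some $p$, the maps $S_{p,q}$ generate a nondegenerate group. Then statements (i)--(iii) of Theorem \ref{thm:mix} hold with $\gamma=1$, for some $c,K>0$.
\end{thm}
\begin{proof}See \ref{app:gen}.\end{proof}

\begin{rem}
If $v_\omega(\cdot,t)$ depends on only boundedly many symbols near $t$, then \eqref{eq:holder} holds for every $\lambda$. In that case there is no restriction on the strength or the speed of the stirring.
\end{rem}

\section{Verification of nondegeneracy}

Let $\mathfrak g$ be the smallest $C^\infty$-closed Lie algebra of vector fields that contains $u_0,u_1$ and is invariant under their flows. Call $x\in M$ \emph{regular} if the jets $(Y(x);\nabla Y(x))$, $Y\in\mathfrak g$, include every pair of a vector and a trace-free matrix. The set $Z$ of non-regular points is closed and invariant under both flows.

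\begin{thm}[Sufficient condition and genericity]\label{thm:rank}\leavevmode
\begin{description}
\item[(i)] Suppose that $Z$ carries no probability measure invariant under both flows, and that $M\setminus Z$ is connected and has full volume. Then $(u_0,u_1)$ is nondegenerate.
\item[(ii)] Nondegenerate pairs form a $C^1$-open and $C^\infty$-dense set of pairs of smooth divergence-free fields.
\end{description}
\end{thm}
\begin{proof}See \ref{app:rank}.\end{proof}

\section{Example: the chaotically forced ABC flow}

As in \cite{BH}, we modulate one amplitude of the ABC flow:
\begin{equation}\label{eq:abc}
\begin{split}
\dot x&=\big(A+\eps f_\omega(t/\delta)\big)\sin z+C\cos y,\\
\dot y&=B\sin x+\big(A+\eps f_\omega(t/\delta)\big)\cos z,\\
\dot z&=C\sin y+B\cos x.
\end{split}
\end{equation}
(The aperiodic equations printed in \cite{BH} have an extra factor $A$ in the second line. We follow the form of the time-periodic equations there.)

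\begin{thm}[No permanent barriers in the forced ABC flow]
If $BC\ne0$, then the pair $(u_0,u_1)$ in \eqref{eq:abc} is nondegenerate. Hence Theorem \ref{thm:mix} applies for every chaotic signal.
\end{thm}
\begin{proof}
Put $s=\sin z$, $k=\cos z$, $e=(s,k,0)$ and $e'=(k,-s,0)$. The algebra $\mathfrak g$ contains $u_1=e$ and $w=u_0-Au_1$. The pullback of $w$ by the time-$t$ flow of $u_1$ is the real part of
\[
B\exp(i(x+ts))\,\big[(0,-i,1)-te'\big]+C\exp(i(y+tk))\,\big[(1,0,-i)+ite'\big].
\]
Fix a point with $z\notin\frac\pi4\mathbb Z$, and let $J$ be the space of jets of $\mathfrak g$ there. The jet of the pullback is an exponential polynomial in $t$ with the four distinct frequencies $\pm s,\pm k$. The real and imaginary parts of all its coefficients therefore lie in $J$. The coefficients of degree $0$, $1$ and $2$ in $t$ give, in particular,
\begin{gather*}
(\partial_x;\ \partial_z\otimes dy),\qquad(-\partial_y;\ \partial_z\otimes dx),\qquad(\partial_z;\ \partial_y\otimes dx),\\
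(-e';\ (k\partial_y+e)\otimes dz),\qquad(e';\ -(s\partial_x+e)\otimes dz),\qquad(0;\ e'\otimes dz).
\end{gather*}
The fourth and fifth jets add up to $(0;(k\partial_y-s\partial_x)\otimes dz)$. Since $k^2\ne s^2$, this and the sixth jet span $(0;\partial_x\otimes dz)$ and $(0;\partial_y\otimes dz)$. The fifth jet and the jet $(e;e'\otimes dz)$ of $u_1$ then give $(\partial_x;0)$ and $(\partial_y;0)$. The first two jets now give $(0;\partial_z\otimes dy)$ and $(0;\partial_z\otimes dx)$.

The four matrices obtained generate $\mathfrak{sl}(3)$ under commutators, which correspond to brackets of fields vanishing at the point. With the third jet, we conclude that the point is regular.

The invariant set $Z$ thus lies in finitely many horizontal planes, so the vertical component of $w$ vanishes on it. Invariance under $u_1$ gives
\[
B\cos(x+ts)+C\sin(y+tk)=0\qquad\text{for all }t,\quad(x,y,z)\in Z.
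\]
This forces $|s|=|k|$ and $|B|=|C|$, and it determines $y-x$ or $y+x$. Hence $Z$ is a union of at most four closed orbits of $u_1$. On each of them, $u_1$ preserves only the uniform measure. The field $w$ does not preserve this measure, because its $x$-component $C\cos y$ is not constant along the orbit. Theorem \ref{thm:rank}(i) applies.
\end{proof}

The theorem includes the parameters $A=\sqrt3$, $B=\sqrt2$, $C=1$ used in \cite{BH}. For centered signals, Theorem \ref{thm:life}(i) gives the lifetime of every Diophantine vortex boundary of the steady flow. For $A=0$, the function $B\cos x+C\sin y$ is a first integral of $u_0$, so the rate $\eps^2\delta$ cannot be improved.

\section{Conclusions}

Under fast hyperbolic forcing, the generalized KAM tori of a generic flow are long-lived but transient. They confine fluid for a time $(\eps^2\delta)^{-1+o(1)}$, after which the entire flow mixes exponentially. Finite-time definitions of elliptic barriers, such as that of \cite{BH}, are therefore needed: no permanent vortex boundary exists in this setting.

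Our results have two limitations. The driving system must be uniformly hyperbolic, and it must be fast compared with the straining of the fluid ($\delta\le\delta_0$, or $\lambda>2L$). The threshold $\delta_0$ is not explicit. In particular, we do not claim that the specific Duffing trajectory used in \cite{BH} meets these assumptions. Slow forcing and nonuniformly hyperbolic attractors remain open.

\appendix

\section{Observables transported by the flow}

A volume-preserving diffeomorphism $g$ acts unitarily on $H$ by $U_g\phi=\phi\circ g^{-1}$. We write $U_a^\tau$ for the action of $F_a^\tau$. Let $\cP$ be the real vector space of compressions to $H$ of self-adjoint classical pseudodifferential operators of order zero, and let $\overline\cP$ be its norm closure. We use the following standard facts.

The space $\overline\cP$ is the self-adjoint part of a $C^*$-algebra that contains the compact operators. The principal symbol identifies its quotient by the compact operators with $C(S^*M)$ \cite{Se}. For smooth $g$, conjugation by $U_g$ preserves $\cP$ and transforms symbols by the action of $g$ on $S^*M$. For a smooth divergence-free field $Y$ and $P\in\cP$,
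\begin{equation}\label{eq:cald}
D_YP:=[Y\cdot\nabla,P]\in\cP,\qquad\|D_YP\|\le K_P\|Y\|_{C^1}.
\end{equation}
This follows from the Calder\'on--Coifman--Meyer theorem: the commutator of a first-order pseudodifferential operator with a function $y$ has $L^2$ operator norm at most $K\|y\|_{C^1}$ \cite[\S3.6]{Ta}. Indeed, write $Y\cdot\nabla$ as a sum of terms $yX$ with fixed smooth fields $X$, and use $[yX,P]=y[X,P]+[y,PX]+P\circ(Xy)$. We abbreviate $D_i=D_{u_i}$.

\begin{lem}\label{lem:cert}\leavevmode
\begin{description}
\item[(i)] The pair $(u_0,u_1)$ is nondegenerate if and only if $D_0P_0+D_1P_1\ge3$ for some $P_0,P_1\in\cP$.
\item[(ii)] Let a set of $C^1$ maps $g$ generate a nondegenerate group. Suppose that conjugation by each $U_g$ maps $\overline\cP$ onto itself and transforms symbols by the action of $g$. Then $\sum_{i=1}^r(U_{g_i}^*P_iU_{g_i}-P_i)\ge3$ for some $g_i$ in this set and some $P_i\in\cP$.
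\end{description}
\end{lem}
\begin{proof}
In each case, the operators on the left-hand side form a linear subspace of $\overline\cP$. Suppose that it misses the open cone of strictly positive operators. By the Hahn--Banach theorem, some state (a normalized positive functional) vanishes on it.

This state is invariant under the group. In case (ii) this is immediate. In case (i) it holds because, along the flow of $u_i$, the norm derivative of $U_t^*PU_t$ is $D_i(U_t^*PU_t)$.

On compact operators the state has the form $\operatorname{tr}(T\,\cdot)$, where $T\ge0$ is of trace class and commutes with the group. If $T\ne0$, a positive eigenvalue of $T$ has a finite-dimensional invariant eigenspace. If $T=0$, the state is an invariant probability measure on $S^*M$. Both alternatives contradict nondegeneracy. The subspace therefore meets the cone, and we rescale.

Conversely, an invariant measure or a finite-dimensional invariant subspace defines an invariant state. Such a state vanishes on $D_0P_0+D_1P_1$.
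\end{proof}

For $P\in\cP$ and times $a,\tau$ in either order, set
\[
P_a^\tau=(U_a^\tau)^*PU_a^\tau,\qquad\text{so that}\qquad\partial_\tau P_a^\tau=(D_{v(\tau)}P)_a^\tau .
\]
This is the observable $P$ measured at time $\tau$ and expressed at time $a$.

\begin{lem}\label{lem:comp}
Let $v,v'$ be two velocity fields with rate of strain at most $L$. Put
\[
W_s=U_s^\tau[v']\,U_\tau^s[v],\qquad X_s=(F_s^\tau[v'])_*\big(v'(s)-v(s)\big).
\]
Then $P_a^\tau[v']=(W_a^*PW_a)_a^\tau[v]$ and
\begin{equation}\label{eq:comp}
W_a^*PW_a-P=\int_a^\tau W_s^*(D_{X_s}P)W_s\,ds .
\end{equation}
Moreover, for every vector field $Y$,
\begin{equation}\label{eq:push}
\|(F_s^\tau)_*Y\|_{C^1}\le K(1+|s-\tau|)e^{2L|s-\tau|}\|Y\|_{C^1}.
\end{equation}
\end{lem}
\begin{proof}
The first identity follows from $U_a^\tau[v']=W_aU_a^\tau[v]$. On smooth functions we have $\partial_sW_s=(X_s\cdot\nabla)W_s$, and $W_\tau=I$. This gives \eqref{eq:comp}.

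Along trajectories, an advected field obeys $\dot Y=(\nabla v)Y$. Its gradient $G=\nabla Y$ obeys $\dot G=(\nabla v)G-G(\nabla v)+O(|Y|)$. Only the symmetric part of $\nabla v$ contributes to the growth of $|Y|$ and of the Hilbert--Schmidt norm of $G$. Gronwall's inequality gives \eqref{eq:push}.
\end{proof}

If $\lambda>2L$, then \eqref{eq:holder} and \eqref{eq:cald}--\eqref{eq:push} imply
\begin{equation}\label{eq:reg}
\|P_a^\tau(\omega)-P_a^\tau(\omega')\|\le K_Pe^{-\lambda k},\qquad k\ge0,
\end{equation}
in two situations: when $a\le\tau$ and $\omega_i=\omega_i'$ for all $i\le\tau+k$, and when $a\ge\tau$ and $\omega_i=\omega_i'$ for all $i\ge\tau-k$.

\section{A forward--backward estimate}

Divide the indices into blocks $I_j=[(j-1)\ell,j\ell)$. Let $\cF_j$ be generated by the symbols in the blocks up to $j$. Let $\E_j$ be the conditional expectation given all symbols outside $I_j$. For a Gibbs measure, $\E_j$ is a finite sum over the admissible words in $I_j$. The conditional probability $p_j(\omega)$ of the word of $\omega$ is bounded below and is H\"older continuous in $\omega$ \cite{Ru}.

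Fix $\Lambda>0$ and $\rho\in(0,1)$. A family of self-adjoint operators $Q_j(\omega)$ is \emph{forward regular} if $\|Q_j\|\le\Lambda$ and
\[
\|Q_j(\omega)-Q_j(\omega')\|\le\Lambda\rho^k
\]
whenever $\omega,\omega'$ agree on all blocks up to $j+k$, $k\ge0$. It is \emph{backward regular} if the same holds whenever they agree on all blocks from $j-k$ onward. All operators below are strongly continuous in $\omega$.

\begin{prop}\label{prop:fb}
Let $\cU(\omega)$ be unitary. Let $Q_1,\dots,Q_n$ and $R_1,\dots,R_{n+1}$ be forward regular, and let $Q_j'=\cU Q_j\cU^*$ be backward regular. Suppose that, for some $0<b\le\Lambda$ and all $j$ and $\omega$,
\begin{equation}\label{eq:drift}
\E_j[Q_j+R_{j+1}-R_j]\ge2b,\qquad\E_j[Q_j']\le b.
\end{equation}
Then all unit vectors $\phi,\psi$ satisfy
\[
\E|\langle\cU\phi,\psi\rangle|^2\le K\exp(-c\,nb^2/\Lambda^2),
\]
where $c$ and $K$ depend only on $\rho$.
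\end{prop}
\begin{proof}
\emph{Step 1: a one-sided bound.} Suppose only that $\E_j[Q_j+R_{j+1}-R_j]\ge\beta$ for some real $\beta$. Choose $c_0\in(0,1)$ with $\rho e^{2c_0}<1$. We claim that, for $\re z\ge0$ and $\Lambda|z|\le c_0$,
\begin{equation}\label{eq:one}
\E\|e^{-zQ_n}\cdots e^{-zQ_1}\phi\|^2\le K\exp\big(-2\beta n\re z+Kn\Lambda^2|z|^2\big).
\end{equation}

Let $\phi_j$ be the normalization of $e^{-zQ_j}\cdots e^{-zQ_1}\phi$. Let $\omega^{(j)}$ agree with $\omega$ on the blocks up to $j$ and depend only on those blocks. Put $\hat\phi_j(\omega)=\phi_j(\omega^{(j)})$, which is $\cF_j$-measurable. The distances $d_i=\|\phi_i(\omega)-\phi_i(\omega^{(j)})\|$ satisfy $d_0=0$ and
\[
d_i\le e^{2\Lambda|z|}\big(d_{i-1}+\Lambda|z|\rho^{j-i}\big),\qquad1\le i\le j.
\]
Hence $\|\phi_j-\hat\phi_j\|=O(\Lambda|z|)$. Since $\|\phi_j-\phi_{j-1}\|=O(\Lambda|z|)$, we also have $\|\hat\phi_j-\hat\phi_{j-1}\|=O(\Lambda|z|)$.

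Set $Y_j=\langle(Q_j+R_{j+1}-R_j)\hat\phi_{j-1},\hat\phi_{j-1}\rangle$. The terms containing $R$ telescope, up to an error $O(\Lambda+n\Lambda^2|z|)$. Expanding each factor $\|e^{-zQ_j}\phi_{j-1}\|$ to first order gives
\[
\log\|e^{-zQ_n}\cdots e^{-zQ_1}\phi\|=-\re z\sum_{j=1}^nY_j+O(1+n\Lambda^2|z|^2).
\]
By assumption, $\E[Y_j|\cF_{j-1}]\ge\beta$.

Let $Z_j=Y_j-\E[Y_j|\cF_{j-1}]$. For $i<j$ we have $\E[Z_j|\cF_i]=0$. For $i\ge j$, forward regularity shows that $Z_j$ oscillates by $O(\Lambda\rho^{i-j})$ on each atom of $\cF_{i-1}$. The martingale $\E[\sum_jZ_j|\cF_i]$, $i\ge0$, therefore starts at zero and has increments $O(\Lambda\rho^{\max(i-n,0)})$. The Azuma--Hoeffding inequality gives
\[
\E\exp\Big(-2\re z\sum_jZ_j\Big)\le\exp(Kn\Lambda^2|z|^2),
\]
which proves \eqref{eq:one}. The same proof applies to backward regular families, with the order of the blocks reversed.

\emph{Step 2: combining the two directions.} Consider the entire $L^2(\mu)$-valued function
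\[
G(z)=\langle\cU e^{-zQ_n}\cdots e^{-zQ_1}\phi,\psi\rangle=\langle\cU\phi,e^{-\bar zQ_1'}\cdots e^{-\bar zQ_n'}\psi\rangle .
\]
For $\re z\ge0$, apply \eqref{eq:one} to the first expression with $\beta=2b$. For $\re z\le0$, apply its backward version to the second expression, with the operators $-Q_j'$, the parameter $-\bar z$, $R_j=0$ and $\beta=-b$. On a circle $|z|=r\le c_0/\Lambda$, we obtain
\[
\log\E|G(z)|^2\le K+Kn\Lambda^2r^2+
\begin{cases}-4bn\re z,&\re z\ge0,\\ \phantom{-}2bn\,|\re z|,&\re z\le0.\end{cases}
\]
The left-hand side is subharmonic. Averaging over the circle yields
\[
\log\E|G(0)|^2\le K+Kn\Lambda^2r^2-\tfrac2\pi\,bnr .
\]
Now take $r$ to be a small multiple of $b/\Lambda^2$.
\end{proof}

We will build $Q_j$ by inserting prescribed words into the driving sequence. Let $q^0,\dots,q^r\in\Sigma$ agree outside $[-m_0,m_0]$. Fix $m_1$ so that any two symbols can be joined by admissible words of every length at least $m_1-1$. For $m>m_0$, take $\ell=2(m+m_1)$, and let $\tau_j=(j-\frac12)\ell$ be the center of $I_j$.

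Let $\omega^{j,i}$ equal $\omega$ outside $I_j$, and equal the translate of $q^i|_{[-m,m]}$ on $[\tau_j-m,\tau_j+m]$. Fill the rest of $I_j$ with connecting words that depend only on the two symbols adjacent to $I_j$, and not on $i$. The weights
\[
\chi_{j,i}(\omega)=\mathbf 1\{\omega=\omega^{j,i}\}/p_j(\omega)
\]
are forward and backward regular, with constants depending on $m$. For every function $\Theta$ of $\omega$,
\begin{equation}\label{eq:chi}
\E_j[\chi_{j,i}\Theta]=\Theta(\omega^{j,i}).
\end{equation}

\section{Proof of Theorem \ref{thm:mix}}\label{app:mix}

\subsection{Statement (i)}

Measure time in units of $\delta$. The velocity becomes $v_\omega=\delta(u_0+\eps f_\omega u_1)$, and the final time is $T=t/\delta$. Since $L=O(\delta)$, we may assume $4L\le\lambda$. Take $P_0,P_1$ from Lemma \ref{lem:cert}(i), and fix $\kappa>0$ with
\[
\kappa\,(\|D_1P_0\|+\|D_1P_1\|)\le\tfrac12 .
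\]

\emph{Choice of words.} There are $q^0,q^1\in\Sigma$, differing in finitely many symbols, with
\[
\Delta:=\int_{\mathbb R}(f_{q^1}-f_{q^0})\,ds\ne0 .
\]
Suppose not. Given $\omega,\omega'$, compare $\omega$ with a sequence equal to $\omega'$ on $[0,n]$ and to $\omega$ outside $[-m_1,n+m_1]$. This gives $\int_0^n(f_{\omega'}-f_\omega)\,ds=O(1)$ uniformly, contradicting \eqref{eq:var}.

Shifting both sequences, we may assume $|\int_0^\infty(f_{q^1}-f_{q^0})\,ds|<\kappa|\Delta|/2$. For $1\le j\le n:=\lfloor T/\ell\rfloor$, put
\[
\Delta_j^-=\int_0^{\tau_j}(f_{\omega^{j,1}}-f_{\omega^{j,0}})\,ds,\qquad
\Delta_j^+=\int_{\tau_j}^T(f_{\omega^{j,1}}-f_{\omega^{j,0}})\,ds .
\]
The integrand is $O(e^{-\lambda|s-\tau_j|})$ uniformly in $m$. As $m\to\infty$, it converges uniformly to $(f_{q^1}-f_{q^0})(s-\tau_j)$. We can therefore fix $m$, independently of $\eps$ and $\delta$, so that for all $\omega$, $j$ and $T$,
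\begin{equation}\label{eq:kappa}
|\Delta_j^-/\Delta-1|\le\kappa,\qquad|\Delta_j^+/\Delta|\le\kappa .
\end{equation}
From now on, constants may depend on $m$.

\emph{First-order expansion.} Fix $P\in\cP$, and let $\omega,\omega'$ differ only in $I_j$. For $a\in\{0,T\}$ we have
\begin{equation}\label{eq:exp}
P_a^{\tau_j}(\omega')-P_a^{\tau_j}(\omega)=\eps\delta\Big(\int_a^{\tau_j}(f_{\omega'}-f_\omega)\,ds\Big)(D_1P)_a^{\tau_j}(\omega)+O(\eps\delta^2).
\end{equation}
To see this, note that in Lemma \ref{lem:comp}
\[
X_s=\eps\delta\,(f_{\omega'}-f_\omega)(s)\,(F_s^{\tau_j})_*u_1,
\]
where the difference of the signals is $O(e^{-\lambda|s-\tau_j|})$. We have $\partial_s(F_s^{\tau_j})_*u_1=\delta(F_s^{\tau_j})_*[u_0,u_1]$. Hence \eqref{eq:push} gives
\[
\|(F_s^{\tau_j})_*u_1-u_1\|_{C^1}\le K\delta(1+|s-\tau_j|)^2e^{2L|s-\tau_j|}.
\]
Applying \eqref{eq:comp} to $D_1P$ also gives $\|W_s^*(D_1P)W_s-D_1P\|=O(\eps\delta)$. Inserting these two bounds in \eqref{eq:comp}, and using \eqref{eq:cald}, proves \eqref{eq:exp}.

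\emph{The observables.} Put $g_j=\E_j\int_{I_j}f\,ds$ and $\widehat P_j=\ell P_1-\eps g_jP_0$. These depend only on the symbols outside $I_j$, in a H\"older way, and $|g_j|\le\ell$. Define
\[
\cU=U_0^T,\qquad Q_j=\frac{\chi_{j,1}-\chi_{j,0}}{\Delta}\,(\widehat P_j)_0^{\tau_j},\qquad R_j=\eps\,(P_0)_0^{(j-1)\ell}.
\]
Then $Q_j'$ is given by the same formula as $Q_j$, with $(\widehat P_j)_T^{\tau_j}$ in place of $(\widehat P_j)_0^{\tau_j}$. By \eqref{eq:reg}, the regularity assumptions of Proposition \ref{prop:fb} hold, with $\Lambda$ and $\rho$ independent of $\eps$ and $\delta$.

From \eqref{eq:chi} and \eqref{eq:exp},
\begin{align*}
\E_jQ_j&=\eps\delta\,(\Delta_j^-/\Delta)\,(D_1\widehat P_j)_0^{\tau_j}(\omega^{j,0})+O(\eps\delta^2),\\
\E_jQ_j'&=-\eps\delta\,(\Delta_j^+/\Delta)\,(D_1\widehat P_j)_T^{\tau_j}(\omega^{j,0})+O(\eps\delta^2).
\end{align*}
Furthermore,
\[
R_{j+1}-R_j=\eps\delta\int_{I_j}\big(D_0P_0+\eps f_\omega(s)D_1P_0\big)_0^s(\omega)\,ds .
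\]
Changing the upper index $s$ to $\tau_j$, and the flow from that of $\omega$ to that of $\omega^{j,0}$, alters the integrand by $O(\delta)$. Thus
\[
\E_j[R_{j+1}-R_j]=\eps\delta\,\big(\ell D_0P_0+\eps g_jD_1P_0\big)_0^{\tau_j}(\omega^{j,0})+O(\eps\delta^2).
\]
We now add, using
\[
D_1\widehat P_j+\ell D_0P_0+\eps g_jD_1P_0=\ell\,(D_0P_0+D_1P_1)\ge3\ell
\]
and $\kappa\|D_1\widehat P_j\|\le\ell/2$. With \eqref{eq:kappa}, this gives
\[
\E_j[Q_j+R_{j+1}-R_j]\ge\tfrac52\eps\delta\ell-K\eps\delta^2,\qquad\E_jQ_j'\le\tfrac12\eps\delta\ell+K\eps\delta^2 .
\]
For small $\delta_0$, condition \eqref{eq:drift} holds with $b=\eps\delta\ell$. Proposition \ref{prop:fb} gives the bound $K\exp(-cn\eps^2\delta^2)$. Since $n=\lfloor t/(\delta\ell)\rfloor$, statement (i) follows.

\subsection{Statements (ii) and (iii)}

Return to the original time, and let $\gamma'=c\gamma$ be the rate in (i). Summing (i) over pairs of Laplace eigenfunctions bounds the Hilbert--Schmidt norm of $U_0^t:H^d\to H^{-d}$ on mean-zero functions. Hence
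\[
\E\|U_0^t\|^2_{H^d\to H^{-d}}\le Ke^{-\gamma't}.
\]
By the Borel--Cantelli lemma, this norm is almost surely $O(e^{-\gamma't/4})$ at integer times. The bound extends to all times, since flow maps over unit intervals act boundedly on $H^{-d}$. Interpolation with $L^2$ gives
\begin{equation}\label{eq:sob}
\|U_0^t\|_{H^s\to H^{-s}}\le De^{-\gamma'st/(4d)},\qquad0<s\le d .
\end{equation}
The case $s=1$ is (ii).

For (iii), let $\phi=\mathbf 1_V-\vol V$. We have $\|\phi\|^2_{H^{1/4}}\le K(1+\area\partial V)$, because translating $\mathbf 1_V$ by $h$ in a chart changes it by $O(|h|\area\partial V)$ in squared $L^2$ norm. The same bound applies to $U_0^t\phi$ and $F_0^t(V)$. Therefore,
\[
\|\phi\|^2\le\|U_0^t\phi\|_{H^{-1/4}}\|U_0^t\phi\|_{H^{1/4}}\le KDe^{-\gamma't/(16d)}\|\phi\|_{H^{1/4}}\big(1+\area F_0^t(\partial V)\big)^{1/2}.
\]
This proves (iii), with an exceptional set of $\omega$ that does not depend on $V$. \qed

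\section{Proof of Theorem \ref{thm:life}}\label{app:life}

We first show that, for smooth $\phi$ and every $x\in M$,
\begin{equation}\label{eq:slow}
\big|\E\,\phi(F_0^t(x))-\phi(x)\big|\le t\,\big(\|u_0\cdot\nabla\phi\|_\infty+K\gamma\|\phi\|_{C^2}\big).
\end{equation}
In the rescaled time of \ref{app:mix}, let $x(s)$ be the trajectory of $x$, and put $g=u_1\cdot\nabla\phi$. The derivative of $\phi$ along $x(s)$ is $\delta u_0\cdot\nabla\phi+\eps\delta f(s)g$. It therefore suffices to prove
\begin{equation}\label{eq:dec}
|\E[f(s)\,g(x(s))]|\le K\eps\delta\|g\|_{C^1}.
\end{equation}

Let $j=\lfloor s\rfloor$. For $0\le i\le j$, choose a sequence that agrees with $\omega$ up to index $i$ and depends only on those symbols. Advect $x$ with the velocity of that sequence until time $i$, and with $\delta u_0$ from time $i$ to time $s$. Call the result $y_i$. Gronwall's inequality and \eqref{eq:holder} give, for small $\delta_0$,
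\[
\dist(x(s),y_j)\le K\eps\delta,\qquad\dist(y_i,y_{i-1})\le K\eps\delta\,e^{K\delta(j-i)}.
\]
The point $y_0$ is deterministic, and $y_i$ depends only on the symbols up to $i$. Since $f$ is centered, exponential mixing of the Gibbs measure \cite{Bo} gives $|\E[f(s)\mid\omega_k,\,k\le i]|\le Ke^{-c(j-i)}$. Telescoping $g(x(s))$ along the points $y_i$ now proves \eqref{eq:dec}, provided that $K\delta_0<c$.

Statement (ii) follows by multiplying \eqref{eq:slow} by $|\phi(x)|$ and integrating.

For (i), choose coordinates $(\theta,r)$ near $\partial V$ in which $V=\{r\le0\}$. We arrange that, on $\{r=0\}$, the flow is $\dot\theta=\Omega$ and the volume density equals one. Incompressibility then gives $u_0\cdot\nabla r=O(r^2)$.

Suppose that $u_0\cdot\nabla r=r^Na(\theta)+O(r^{N+1})$ with $N\ge2$. The net flux through each torus $r=\text{const}$ vanishes, so $a$ has zero mean. As $\Omega$ is Diophantine, the equation $\Omega\cdot\nabla k=-a$ has a smooth solution. Replacing $r$ by $r+r^Nk(\theta)$ preserves the normalizations and raises $N$ by one. We may thus assume $u_0\cdot\nabla r=O(r^N)$ with $N$ as large as we wish.

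For small $h$, let $\phi$ be a cutoff in $r/h$, with values in $[0,1]$, that equals $1$ on $V$ and vanishes outside $V\cup\{0<r<h\}$. Then $\|u_0\cdot\nabla\phi\|_\infty=O(h^{N-1})$ and $\|\phi\|_{C^2}=O(h^{-2})$. By \eqref{eq:slow},
\[
\E\vol(F_0^t(V)\setminus V)\le Kh+\int_V\E\big[1-\phi(F_0^t(x))\big]dx\le Kh+Kt\,(h^{N-1}+\gamma h^{-2}).
\]
Take $h=\gamma^{\kappa/3}$ and $N\ge2+3/\kappa$. If this $h$ is not small, the claim holds trivially with a larger $K_\kappa$. \qed

\section{Proof of Theorem \ref{thm:gen}}\label{app:gen}

Apply Lemma \ref{lem:comp} with $\tau=0$, $v=v_p$ and $v'=v_q$. Since $\lambda>2L$, the norm $\|X_s\|_{C^1}$ decays exponentially as $|s|\to\infty$. The maps $F_a^0(q)\circ F_0^a(p)$ form the flow of the time-dependent field $-X_a$, so they converge in $C^1$ as $a\to\pm\infty$. Exchanging $p$ and $q$ shows that their inverses converge too.

Let $W_q^\pm$ be the unitary operators of the limits $h_{p,q}^\pm$. By \eqref{eq:comp}, $W_a^*PW_a$ converges in norm to $(W_q^\pm)^*PW_q^\pm$, and the same holds for the inverses. Conjugation by $W_q^\pm$ therefore maps $\overline\cP$ onto itself and transforms symbols by the action of $h^\pm_{p,q}$.

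Lemma \ref{lem:cert}(ii) now provides $q^1,\dots,q^r$ and $P_1,\dots,P_r\in\cP$ with
\[
\sum_{i=1}^r\Big[(W_i^-)^*W_i^+P_i(W_i^+)^*W_i^--P_i\Big]\ge3,\qquad W_i^\pm:=W_{q^i}^\pm .
\]
Choose $\widetilde P_i\in\cP$ within distance $1/(2r)$ of $W_i^+P_i(W_i^+)^*$. Put $q^0=p$, $W_0^\pm=I$ and $\widetilde P_0=-\sum_{i\ge1}P_i$. Then
\begin{equation}\label{eq:pm}
\sum_{i=0}^r(W_i^-)^*\widetilde P_iW_i^-\ge\tfrac52,\qquad\sum_{i=0}^r(W_i^+)^*\widetilde P_iW_i^+\le\tfrac12 .
\end{equation}
For $j\le n=\lfloor t/\ell\rfloor$, define
\[
\cU=U_0^t,\qquad Q_j=\sum_{i=0}^r\chi_{j,i}\,(\widetilde P_i)_0^{\tau_j},\qquad R_j=0 .
\]
The regularity assumptions of Proposition \ref{prop:fb} hold by \eqref{eq:reg}. By \eqref{eq:chi} and Lemma \ref{lem:comp}, the operators $\E_jQ_j$ and $\E_jQ_j'$ are unitarily conjugate to
\[
\sum_{i=0}^r(W_a^{j,i})^*\widetilde P_iW_a^{j,i},\qquad W_a^{j,i}=U_a^{\tau_j}(\omega^{j,i})\,U_{\tau_j}^a(\omega^{j,0}),
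\]
with $a=0$ and $a=t$, respectively.

As $m\to\infty$, these sums converge in norm to the two sums in \eqref{eq:pm}, uniformly in $\omega$, $j$ and $t$. Indeed, by \eqref{eq:comp}, replacing $a$ by $\tau_j\mp N$ causes an error that tends to zero as $N\to\infty$, uniformly in $m>N$. For fixed $N$, the velocity of $\omega^{j,i}$ on $[\tau_j-N,\tau_j+N]$ converges in $C^1$ to the translated velocity of $q^i$. Two further applications of Lemma \ref{lem:comp}, one for each factor of $W_a^{j,i}$, give convergence of the truncated terms.

For large $m$, condition \eqref{eq:drift} therefore holds with $b=1$, and Proposition \ref{prop:fb} proves (i). Statements (ii) and (iii) follow as in \ref{app:mix}. \qed

\section{Proof of Theorem \ref{thm:rank}}\label{app:rank}

\subsection{Statement (i)}

Let $\nu$ be an invariant probability measure on $S^*M$. The fields whose lifts preserve $\nu$ form a closed Lie algebra that is invariant under both flows, so this algebra contains $\mathfrak g$. Over $M\setminus Z$ these lifts span the tangent spaces of $S^*M$. By elliptic regularity, $\nu$ has a smooth density there.

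Given $(x,\xi)$ with $x\notin Z$, choose $Y\in\mathfrak g$ with $Y(x)=0$ and $\nabla Y(x)=\operatorname{diag}(d-1,-1,\dots,-1)$, in a basis whose first dual vector is $\xi$. The lift of $Y$ vanishes at $(x,\xi)$ and has divergence $d(d-1)\ne0$ there. The invariant density must then vanish at $(x,\xi)$. Hence $\nu$ projects to an invariant probability measure on $Z$, which is excluded.

Next, let $\Psi=(\phi_1,\dots,\phi_k)$ be an orthonormal basis of an invariant subspace of $H$. The divergence-free fields $Y$ for which $Y\cdot\nabla$ preserves this subspace again form a closed, invariant Lie algebra containing $\mathfrak g$. Thus $Y\cdot\nabla\Psi=N_Y\Psi$ for $Y\in\mathfrak g$, with constant skew-Hermitian matrices $N_Y$. By elliptic regularity, $\Psi$ is smooth on $M\setminus Z$.

Given $x\notin Z$ and $e\in T_xM$, choose $Y\in\mathfrak g$ with $Y(x)=0$ and $\nabla_eY=e$. Differentiating at $x$ gives $d\Psi(e)=N_Y\,d\Psi(e)$, so $d\Psi(e)=0$. Hence $\Psi$ is constant almost everywhere. As it has zero mean, it vanishes, a contradiction.

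\subsection{Statement (ii)}

Openness follows from Lemma \ref{lem:cert}(i) and \eqref{eq:cald}. For density, we adapt Lobry's transversality argument \cite{Lo} to show that $Z$ can be made empty.

After a small perturbation, $u_0$ and $u_1$ have no common zero. Then $M=M_0\cup M_1$, where $M_i$ is compact and $u_i\ne0$ on $M_i$. Near a point of $M_0$, choose volume-preserving coordinates with $u_0=\partial_1$.

The map $\partial_1$ sends homogeneous divergence-free polynomial fields of degree $n+1$ onto those of degree $n$. Indeed, one integrates in $x_1$ and corrects the divergence by a term independent of $x_1$. Local divergence-free fields extend to $M$ by cutting off a potential. Consequently, the trace-free jets of the brackets $\operatorname{ad}_{u_0}^{2k}u_1=\partial_1^{2k}u_1$, $0\le k\le N$, can be varied freely and independently at that point by varying $u_1$.

The space of such jets has dimension $d^2+d-1$. The $(N+1)$-tuples that fail to span it have codimension $N+3-d^2-d$, which exceeds $d$ for large $N$. By parametric transversality, an arbitrarily small perturbation of $u_1$ makes these jets span at every point of $M_0$. This property is open. Exchanging the roles of the two fields, a still smaller perturbation of $u_0$ achieves the same on $M_1$. Then $Z$ is empty, and (i) applies. \qed

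\end{document}
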